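\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\G}{\Gamma}
\newcommand{\ka}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
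\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{\bfseries Selberg zeta functions and a converse of Sunada's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension, two convex cocompact hyperbolic manifolds with Fuchsian ends have the same Selberg zeta function if and only if they arise from Sunada's construction. In particular, the scalar resonances determine the commensurability class and the limit set. We also obtain a uniqueness theorem with no assumption on the curvature or the topology of the interior: after a generic compactly supported perturbation of the ends, any two manifolds having those ends and the same resonances are isometric. Both results come from a functional equation for a family of Fredholm determinants, which recovers the traces of the diagonal blocks of the scattering matrix from its poles.

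\smallskip
\noindent\textbf{2020 Mathematics Subject Classification:} {\it Primary} 11M36, 58J53, {\it Secondary} 35P25, 35R30.
\end{abstract}

\tableofcontents

\section{Introduction}

In 1964, Milnor (\cite{M}) found two non-isometric flat tori with the same spectrum. Hyperbolic examples were given by Vign\'eras (\cite{V}), and Sunada (\cite{Su}) obtained a general construction by imitating Gassmann's number fields with equal Dedekind zeta functions. For number fields, Gassmann's construction accounts for all coincidences of zeta functions. For manifolds the converse is much harder, because nothing plays the role of the base field. Isospectral arithmetic hyperbolic surfaces are commensurable (\cite{R1}; see \cite{KM} for recent progress on congruence manifolds), but the question is open for general closed hyperbolic surfaces and $3$-manifolds (see \cite{R2}). The generic converse of Pesce (\cite{P}) assumes a common covering from the outset.

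Our purpose is to prove the converse of Sunada's theorem for a class of hyperbolic manifolds of infinite volume in all dimensions, and to treat variable curvature by the same method.

To explain the idea, we recall the case of a compact Riemann surface. There the Selberg zeta function $Z_\G(s)$ is the regularized determinant of $\Delta-s(1-s)$ divided by a gamma factor, and $Z_\G(1-s)/Z_\G(s)$ is a product of multiple sine functions. Kurokawa, Wakayama and Yamasaki (\cite{KWY}) extended both facts to determinants of higher depth. At every depth the factor in the functional equation depends only on the genus. In infinite volume, the multiple sine functions are accompanied by a scattering determinant (see \cite{BJP}). We shall see that this determinant is a power series in a sine function, and that its coefficients contain enough information to recover the geometry.

Let $n\ge1$, and let $X=\G\backslash\bH^{n+1}$ be an orientable hyperbolic manifold. We say that $X$ has {\it Fuchsian ends} if its convex core is a compact $(n+1)$-manifold with non-empty totally geodesic boundary. Every orientable compact hyperbolic manifold with totally geodesic boundary occurs as such a core. The Selberg zeta function is
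\[
 Z_\G(s):=\exp\Bigl(-\sum_{P}\sum_{m=1}^\infty
 \frac{e^{-sm\ell(P)}}{m\det\bigl(1-e^{-m\ell(P)}\theta(P)^m\bigr)}\Bigr)\qquad(\Re s>n),
\]
where $P$ runs over the oriented primitive closed geodesics, $\ell(P)$ is the length and $\theta(P)\in SO(n)$ is the holonomy. The {\it resonances} are the poles of the meromorphic continuation of $(\Delta_X-s(n-s))^{-1}$, always counted with multiplicity. We call $X_1,X_2$ a {\it Sunada pair} if, after conjugating one of them, $\G_1$ and $\G_2$ have finite index in a discrete group $\Lambda\subset\mathrm{Isom}(\bH^{n+1})$ and the permutation characters of $\Lambda$ on $\G_1\backslash\Lambda$ and $\G_2\backslash\Lambda$ are equal. Our first main result is as follows.

\begin{thm}\label{thm:sunada}
Let $X_i=\G_i\backslash\bH^{n+1}$ $(i=1,2)$ have Fuchsian ends. The following are equivalent.
\begin{itemize}
\item[$\mathrm{(i)}$] $Z_{\G_1}(s)=Z_{\G_2}(s)$.
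\item[$\mathrm{(ii)}$] $X_1$ and $X_2$ have the same resonances.
\item[$\mathrm{(iii)}$] $X_1$ and $X_2$ have the same resonances in some left half-plane.
\item[$\mathrm{(iv)}$] $X_1$ and $X_2$ form a Sunada pair.
\end{itemize}
In $\mathrm{(iv)}$ one may take for $\Lambda$ the stabilizer of the limit set of $\G_1$.
\end{thm}

No arithmeticity or genericity is assumed, and the ends are not supposed to be isometric. The following consequence is immediate from (iv). Its statement on holonomies concerns $n\ge2$, where the Laplacian on functions a priori sees only a weighted count of the geodesics of each length.

\begin{cor}
Among hyperbolic $(n+1)$-manifolds with Fuchsian ends, $Z_\G(s)$ determines the commensurability class, the limit set up to a M\"obius transformation, the volume of the convex core, and the set of pairs $($length, holonomy up to conjugacy in $O(n))$ of closed geodesics. If $\G$ is normal in the stabilizer of its limit set, then $Z_\G(s)$ determines $X$ up to isometry.
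\end{cor}

We next allow variable curvature. Let $(\Sigma,h)$ be any closed Riemannian $n$-manifold, possibly disconnected, and put
\[
 g_0:=dr^2+\cosh^2r\;h\qquad\text{on }\bR\times\Sigma .
\]
A complete connected Riemannian manifold has {\it warped ends} if, outside a compact set, it is isometric to $((R,\infty)\times\Sigma,g_0)$ for some $\Sigma$ and $R\ge0$. Fuchsian ends are warped, with $R=0$ and $\Sigma$ the boundary of the convex core. Fix $\Sigma$ and $R$. Let $\cM$ be the space of smooth metrics on $[R-1,\infty)\times\Sigma$ which equal $g_0$ for $r\ge R$. It is a Baire space in the $C^\infty$ topology. We say that $X$ {\it has the end} $g\in\cM$ if it is isometric to $((R-1,\infty)\times\Sigma,g)$ outside a compact set.

\begin{thm}\label{thm:generic}
There is a dense $G_\delta$ set $\cM^*\subset\cM$ with the following property. If two complete connected Riemannian manifolds have the same end $g\in\cM^*$ and the same resonances in some left half-plane, then they are isometric.
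\end{thm}

Only the end is generic here, and the two compact parts are arbitrary. When $\Sigma$ is a union of circles or of hyperbolic manifolds, the manifolds in question are hyperbolic near infinity. Some condition on $g$ is necessary, since there are non-isometric Sunada pairs of surfaces with isometric funnels (\cite{BD}).

Let us compare these statements with earlier work. Isoresonant manifolds of infinite volume were constructed by Sunada's method in \cite{BGP,BD}. Borthwick, Judge and Perry (\cite{BJP}) proved that the resonances determine a geometrically finite hyperbolic surface up to finitely many possibilities. For metrics that are hyperbolic near infinity and agree outside a fixed compact set, Borthwick and Perry (\cite{BP}) proved compactness theorems for isoresonant classes. See \cite{DH} for a survey. Uniqueness is known when the whole scattering matrix is given at all energies (\cite{SB}). We stress that our method needs an end of infinite volume and does not settle the question for closed manifolds.

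Both theorems rest on the next one. In Section~\ref{sec:det} we attach to a manifold with warped ends its {\it reflection matrix} $T(\ka)$, where $\ka=s-\frac n2$. Up to explicit functions of $\Delta_\Sigma$, it is the scattering matrix. By a {\it multiplier} we mean a function $f$ with finite support in $(\frac{(n-1)^2}4,\infty)$, and we also write $f$ for the operator $f(\Delta_\Sigma)$.

\begin{thm}\label{thm:det}
Let $X_1,X_2$ be $(n+1)$-manifolds with warped ends, not necessarily with the same cross section. Assume that they have the same resonances in some left half-plane, or that they are hyperbolic with Fuchsian ends and have the same Selberg zeta function. Then, for every multiplier $f$,
\[
 \det\bigl(1-T_1(\ka)f\bigr)=\det\bigl(1-T_2(\ka)f\bigr).
\]
\end{thm}

The paper is arranged as follows. In Section~\ref{sec:det} we introduce determinants $F(\ka;z_1,\dots,z_m)$. The resonances correspond to the zeros of $F(\ka;\sin\pi\ka)$, and a lemma of Carlson's type allows us to replace $\sin\pi\ka$ by an independent variable. The functional equation (Proposition~\ref{prop:fe}) then produces one more variable, and repeating the process proves Theorem~\ref{thm:det}. In Section~\ref{sec:selberg} we expand these determinants over orthogeodesics and read off the permutation character from their asymptotics as $s\to\infty$. In Section~\ref{sec:generic} we show that, for a generic end, the traces $\tr(T(\ka)f)$ determine the Green function.

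Throughout, Laplacians are non-negative, $\bN=\{1,2,\dots\}$, and $C$ denotes a constant which may change from line to line.

\section{Reflection determinants $F(\ka;\bz)$}\label{sec:det}

\subsection{Definition and estimates}

Let $X$ have warped ends. Put $\mu:=\ka^2-\frac{n^2}4=-s(n-s)$. The resolvent $G(\ka):=(\Delta_X+\mu)^{-1}$ continues meromorphically to $\ka\in\bC$ as a map $L^2_{\rm comp}\to H^2_{\rm loc}$, since the metric is asymptotically hyperbolic and even (\cite{MM,G1}).

Let $\{\vp_j\}$ be a real orthonormal basis of $L^2(\Sigma)$ with $\Delta_\Sigma\vp_j=\nu_j^2\vp_j$, $\nu_j\ge0$. Put
\[
 \omega_j^2:=\nu_j^2-\tfrac{(n-1)^2}4,\qquad c_j:=\cosh\pi\omega_j,\qquad \vt_j:=\max(1,c_j).
\]
We call $j$ {\it exceptional} if $\omega_j^2\le0$. There are finitely many such $j$, and they satisfy $|c_j|\le1$. For all other $j$ we have $c_j>1$. Letters without the index $j$ denote the corresponding diagonal matrices.

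Separation of variables leads to the P\"oschl--Teller equation, as in \cite{GZ}. Namely, $Y(r)\vp_j$ is annihilated by $\Delta_{g_0}+\mu$ if and only if $v=(\cosh r)^{n/2}Y$ satisfies
\begin{equation}\label{eq:ode}
 v''=(\ka^2+q)v,\qquad q:=(\omega_j^2+\tfrac14)\sech^2r .
\end{equation}
The outgoing solution is $y_j(r;\ka)=(\cosh r)^{-n/2}\,\mathsf P^{-\ka}_{-1/2+i\omega_j}(\tanh r)$, where $\mathsf P$ is the Ferrers function. Write $\G(a\pm b):=\G(a+b)\G(a-b)$. The values of $\mathsf P$ and $\mathsf P'$ at $0$ give
\[
 y_j(0;\ka)=\frac{2^{-\ka}\sqrt\pi}{\G(\frac34+\frac\ka2\pm\frac{i\omega_j}2)},\qquad
 M_j(\ka):=-\frac{y_j'(0;\ka)}{y_j(0;\ka)}
 =\frac{2\,\G(\frac34+\frac\ka2\pm\frac{i\omega_j}2)}{\G(\frac14+\frac\ka2\pm\frac{i\omega_j}2)} .
\]
Put $Y_j(r)=Y_j(r;\ka):=y_j(r;\ka)/y_j(0;\ka)$. Then $Y_j(r)$ and $Y_j(-r)$ are solutions whose Wronskian, with the weight $\cosh^nr$, equals $2M_j$. From now on, $w:=\sin\pi\ka$. By the reflection formula for $\G$, we have $M_j(-\ka)=M_j(\ka)(c_j-w)/(c_j+w)$. Comparing Cauchy data at $r=0$, we get
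\begin{equation}\label{eq:conn}
 (c_j+w)\,Y_j(r;-\ka)=c_jY_j(r;\ka)+wY_j(-r;\ka).
\end{equation}

Let $\cD$ be the set of $\ka$ such that $G$ is regular at $\pm\ka$ and, for all $j$, the numbers $M_j(\pm\ka)$ and $c_j\pm w$ are finite and non-zero. Its complement is discrete. Take a smooth function $\chi(r)$ equal to $0$ near $r\le R$ and to $1$ for $r\ge R+1$, and put
\[
 u_j:=\bigl(1-G(\ka)(\Delta_X+\mu)\bigr)\bigl(\chi(r)Y_j(-r)\vp_j\bigr).
\]
Then $(\Delta_X+\mu)u_j=0$, and we define the reflection matrix $T(\ka)$ by
\begin{equation}\label{eq:T}
 u_j=Y_j(-r)\vp_j+\sum_kT_{kj}(\ka)Y_k(r)\vp_k\qquad(r\ge R).
\end{equation}
Such an expansion exists for large $\Re\ka$ because $G(\ka)$ maps into $L^2$, and on $\cD$ by continuation. Put $B(\ka):=\vt^{-1/2}T(\ka)\vt^{-1/2}$ and fix $A\ge\frac n2+2$.

\begin{lem}\label{lem:est}
There is $\e>0$ such that $B_{kj}(\ka)=O(e^{-\e(\nu_j+\nu_k)})$ locally uniformly on $\cD$. For $\Re\ka\ge A$ the entries are holomorphic and
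\[
 |B_{kj}(\ka)|\le C|\ka|^Ce^{C\Re\ka}e^{-\e(\nu_j+\nu_k)} .
\]
\end{lem}
\begin{proof}
For a solution $v$ of \eqref{eq:ode}, put $Q=\ka^2+q$, $p=1+|Q|$ and $\mathcal E=|v'|^2+p|v|^2$. Since $\bigl|Q+|Q|\bigr|^2=2|Q|(|Q|+\Re Q)\le4|Q|((\Re\ka)^2+|q|)$, we have
\[
 \frac{|\mathcal E'|}{\mathcal E}\le\frac{|Q+p|}{\sqrt p}+\frac{|p'|}p\le1+2|\Re\ka|+2\sqrt{|q|}+\frac{|p'|}p .
\]
The function $p$ is convex in $\sech^2r$, so the integral of $|p'|/p$ is $O(\log(2+|\ka|+\nu_j))$. Moreover $\int_0^{R+2}\sech r\,dr<\frac\pi2$. By Stirling's formula, $M_j^{\pm1}$ is polynomially bounded in $|\ka|+\nu_j$ for $\Re\ka\ge A$. Hence there is $\theta<\frac\pi2$ such that
\[
 |Y_j(r)|+|Y_j'(r)|\le C|\ka|^Ce^{C\Re\ka+\theta\nu_j}\qquad(|r|\le R+2).
\]
By the spectral theorem, $G(\ka):L^2\to H^1$ is polynomially bounded for $\Re\ka\ge A$. So the same bound holds for the $H^1$-norm of $u_j$ on $R+1\le r\le R+2$. On this interval, the Wronskian of the $k$-th coefficient of $u_j$ with $Y_k(-r)$ equals $2M_kT_{kj}$. This gives the claim, since $\vt_j\asymp e^{\pi\nu_j}$. The same argument applies on compact subsets of $\cD$.
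\end{proof}

In particular, $B(\ka)$ is a holomorphic family of trace class operators on $\ell^2$. For $\bz=(z_1,\dots,z_m)\in\bC^m$, define diagonal matrices $\alpha,\beta$ by $\alpha\pm\beta=\prod_{l=1}^m(c\pm z_l)$, and put
\[
 F(\ka;\bz):=\det\Bigl(\bigl(\alpha-B(\ka)\vt\beta\bigr)\vt^{-m}\Bigr).
\]
This is a Fredholm determinant, because $\alpha_j\vt_j^{-m}=1+O(\vt_j^{-2})$ and $\beta\vt^{1-m}$ is bounded. It is entire and symmetric in $\bz$. For example,
\begin{equation}\label{eq:examples}
 F(\ka;z)=\det(c\vt^{-1}-zB(\ka)),\qquad F(\ka;t,-t)=E(t):=\prod_j\frac{c_j^2-t^2}{\vt_j^2},
\end{equation}
and in general $F(\ka;\bz,t,-t)=E(t)F(\ka;\bz)$.

\subsection{Functional equations and zeros}

\begin{prop}\label{prop:fe}
For $\ka\in\cD$ and $\bz\in\bC^m$, we have
\[
 F(\ka;\sin\pi\ka)\,F(-\ka;\bz)=F(\ka;\bz,\sin\pi\ka).
\]
\end{prop}
\begin{proof}
Let $u$ be any smooth solution of $(\Delta_X+\mu)u=0$, with $k$-th coefficient $p_kY_k(-r)+p_k'Y_k(r)$ on the ends. Green's formula for $u$ and $u_k$ gives $M_kp_k'=\sum_lM_lT_{lk}p_l$, and the sum converges absolutely. The case $u=u_l$ shows that $M_kT_{kl}=M_lT_{lk}$. Hence
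\begin{equation}\label{eq:pp}
 p'=T(\ka)p .
\end{equation}
Apply this to the solutions $u_j$ belonging to $-\ka$, and use \eqref{eq:conn}. With $T=T(\ka)$ and $T^\sharp:=(c+w)^{-1}T(-\ka)(c+w)$, the result is $w+cT^\sharp=T(c+wT^\sharp)$. Therefore
\[
 (c-wT)(\alpha-T^\sharp\beta)=\alpha'-T\beta',\qquad\alpha':=c\alpha+w\beta,\quad\beta':=w\alpha+c\beta ,
\]
and $\alpha',\beta'$ are the matrices belonging to $(\bz,w)$. Now $T^\sharp=\vt^{-1/2}B^\sharp\vt^{3/2}$, where $B^\sharp$ is the conjugate of $B(-\ka)$ by the boundedly invertible matrix $(c+w)\vt^{-1}$. The last identity thus reads
\[
 (c\vt^{-1}-wB)\cdot(\alpha-B^\sharp\vt\beta)\vt^{-m}=(\alpha'-B\vt\beta')\vt^{-m-1},
\]
and it remains to take determinants.
\end{proof}

Put $D(\ka):=F(\ka;\sin\pi\ka)$. Taking $\bz=-w$, we see that $D(\ka)\ne0$ on $\cD$. With \eqref{eq:examples}, it follows that $F(\ka;\cdot)$ is not identically zero for any $m$ and any $\ka\in\cD$. By Hadamard's inequality, Lemma~\ref{lem:est} and Weyl's law, we have $\log|D(\ka)|\le C|\ka|^{n+1}$ for $\Re\ka\ge A$.

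We recall two known facts. Let $\tilde S(s)$ be the normalized scattering operator, characterized by the existence of solutions of the form $y(r;-\ka)\phi-y(r;\ka)\tilde S(s)\phi$. It satisfies $\tilde S(s)\tilde S(n-s)=1$. For $\Re s_0<0$, let $m_{\rm sc}(s_0)$ be the multiplicity of $s_0$ as a scattering pole, that is, the null multiplicity of $\tilde S$ at $n-s_0$ in the sense of \cite{GS}.
\begin{itemize}
\item[(F1)] $m_{\rm sc}(s_0)$ is the multiplicity of $s_0$ as a resonance, increased by $\dim\ker\tilde S(n-s_0)$ if $s_0\in\frac n2-\bN$ (\cite[Theorem 1.1]{G2}).
\item[(F2)] If $X$ is convex cocompact hyperbolic, then the order of $Z_\G$ at $s_0$ is $m_{\rm sc}(s_0)$, decreased by $\chi(X)h_n(k)$ if $s_0=-k\in-\bN$. Here $\chi(X)$ is the Euler characteristic and $h_n(k):=\binom{k+n}n+\binom{k+n-1}n$ (\cite{PP,BO}; see also \cite{GN}).
\end{itemize}

\begin{lem}\label{lem:zeros}
For $\Re\ka_0>A$, the order of $D$ at $\ka_0$ is $m_{\rm sc}(\frac n2-\ka_0)$. If $\ka_0$ is also an integer, then $\dim\ker\tilde S(\frac n2+\ka_0)=\#\{j\mid c_j=0\}$.
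\end{lem}
\begin{proof}
By \eqref{eq:conn} and \eqref{eq:pp},
\[
 \tilde S=y(0;\ka)^{-1}\vt^{1/2}\cdot(c\vt^{-1}-wB)\cdot\vt^{1/2}\frac{y(0;-\ka)}{c+w},\qquad
 \frac{y_j(0;-\ka)}{c_j+w}=\frac{2^{\ka-1}}{\pi^{3/2}}\,\G\Bigl(\frac14+\frac\ka2\pm\frac{i\omega_j}2\Bigr).
\]
For $\Re\ka>A$, the two outer factors are holomorphic invertible diagonal operators of orders $\ka+\frac12$ and $\ka-\frac12$. They do not affect the null multiplicity, and that of the middle factor is the order of its determinant (\cite{GS}). At an integer we have $w=0$, which gives the last assertion.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:det}}

Let $\cC$ be the ring of functions which are holomorphic and $O(|\ka|^Ce^{C\Re\ka})$ in some right half-plane. It is closed under differentiation. Since $\beta=0$ at $\bz=0$, the function $F(\ka;\cdot)$ is bounded, uniformly in $\ka$, on the polydisc of radius $(1+\|B(\ka)\|_1)^{-1}$. So Cauchy's estimates and Lemma~\ref{lem:est} show that all Taylor coefficients of $F$ at $\bz=0$ belong to $\cC$. We need two lemmas from function theory.

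\begin{lem}\label{lem:carlson}
Let $\Phi(\ka,z)=\sum_k\Phi_k(\ka)z^k$ be holomorphic for large $\Re\ka$ and $|z|<1$, with all $\Phi_k\in\cC$. If $\Phi(\ka,\sin\pi\ka)$ vanishes near every large even integer, or near every large odd integer, then $\Phi=0$.
\end{lem}
\begin{proof}
Otherwise the first non-zero $\Phi_k$ vanishes at all these integers. But $\ka^{-C}e^{-C\ka}\Phi_k(\ka)$ is bounded in a half-plane, and an arithmetic progression violates the Blaschke condition.
\end{proof}

\begin{lem}\label{lem:ratio}
Let $H_1,H_2\not\equiv0$ be holomorphic for $\Re\ka>A$, with the same zeros and with $\log|H_i|\le C|\ka|^C$. Then $H_1'/H_1-H_2'/H_2\in\cC$.
\end{lem}
\begin{proof}
Let $\Re\ka_0\ge A+2$ and $\rho=|\ka_0|$. The function $U_i=C(4\rho)^C-\log|H_i|$ is non-negative and superharmonic on $\{\Re\ka>A,\ |\ka|<4\rho\}$. Join a fixed point where $H_1H_2\ne0$ to $\ka_0$ by a Harnack chain of $O(\log\rho)$ discs. By the mean value inequality, the mean of $U_i$ grows by at most a bounded factor from one disc to the next. Hence the harmonic function $\log|H_1/H_2|=U_2-U_1$ has $L^1$-norm $O(\rho^{C})$ on the unit disc about $\ka_0$, and the same bound holds for its gradient at $\ka_0$.
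\end{proof}

We now turn to the theorem itself.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
We attach the index $i$ to the objects belonging to $X_i$, and enlarge $A$ if necessary.

{\it Step 1: one variable.} Let $\Theta$ be a non-zero solution of
\[
 \Theta'/\Theta=\pi h_n(\ka-\tfrac n2)\cot\pi(\ka-\tfrac n2);
\]
this is a product of multiple sine functions (cf.\ \cite{KWY}). For $\Re\ka>A$ it is holomorphic of finite order, and its zeros are the points $\frac n2+k$, of order $h_n(k)$. By Lemma~\ref{lem:zeros} and (F1) or (F2), there are integers $a,e$ such that $D_1$ and $w^a\Theta^eD_2$ have the same divisor in $\Re\ka>A$. We may assume $a\ge0$. By Lemma~\ref{lem:ratio}, there is $\psi\in\cC$ such that, at $z=\sin\pi\ka$,
\[
 \Bigl(\p_\ka\log\frac{F_1}{F_2}-\psi\Bigr)+\pi\cos\pi\ka\,\Bigl(\p_z\log\frac{F_1}{F_2}-\frac az-e\,h_n(\ka-\tfrac n2)\varrho(z)\Bigr)=0 .
\]
Here $\varrho(z)=1/z$ for even $n$ and $\varrho(z)=z/(z^2-1)$ for odd $n$. Multiply by $z(1-z^2)F_1F_2$. We have $\cos\pi\ka=\sqrt{1-z^2}$ near the even integers and $\cos\pi\ka=-\sqrt{1-z^2}$ near the odd ones. Applying Lemma~\ref{lem:carlson} with both signs, we find that each bracket vanishes identically in $(\ka,z)$. The residues of $\p_z\log(F_1/F_2)$ in $z$ are integers, while $h_n$ is not constant. So $e=0$, and $F_1(\ka;z)/(z^aF_2(\ka;z))$ is independent of $z$.

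{\it Step 2: several variables.} Write $\bz^a=(z_1\cdots z_m)^a$. We claim that, for every $m$,
\begin{equation}\label{eq:cross}
 \bz'^{\,a}F_1(\ka;\bz)F_2(\ka;\bz')=\bz^aF_1(\ka;\bz')F_2(\ka;\bz)\qquad(\ka\in\cD,\ \bz,\bz'\in\bC^m).
\end{equation}
For $m=1$ this is Step 1 and analytic continuation. Assume it for $m$, replace $\ka$ by $-\ka$ and use Proposition~\ref{prop:fe}. We obtain
\[
 \bz'^{\,a}F_1(\ka;\bz,z)F_2(\ka;\bz',z)=\bz^aF_1(\ka;\bz',z)F_2(\ka;\bz,z)
\]
for $z=\sin\pi\ka$. Lemma~\ref{lem:carlson}, applied to each Taylor coefficient in $(\bz,\bz')$, gives the same for all $z$. Thus $F_1(\ka;\bz,z)/(\bz^az^aF_2(\ka;\bz,z))$ does not depend on $\bz$. Being symmetric in its $m+1$ variables, it does not depend on $z$ either. This proves \eqref{eq:cross}.

{\it Step 3: separation of the modes.} By \eqref{eq:examples} and \eqref{eq:cross}, $E_1(t)$ is proportional to $t^{2a}E_2(t)$. So the non-zero numbers $c_j^2$ are the same for $X_1$ and $X_2$, with multiplicity, and the value $0$ occurs $a$ more times for $X_1$. Let $m$ be even. Then $\alpha_j$ is an even function of $c_j$, and $(\alpha_j,\beta_j)=(z_1\cdots z_m,0)$ when $c_j=0$. For generic $\bz$,
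\[
 F_i(\ka;\bz)=\det(\alpha\vt^{-m})\det\bigl(1-B_i\vt\beta\alpha^{-1}\bigr),
\]
and the first factors for $i=1,2$ have ratio $\bz^a$. The ratio of the second factors is therefore independent of $\bz$. It equals $1$, as one sees at $\bz=(t,-t,\dots,t,-t)$. Put $b_j=1/c_j$, with $b_j=0$ if $c_j=0$. We have proved that
\begin{equation}\label{eq:tanh}
 \det(1-B_1\vt f)=\det(1-B_2\vt f)
\end{equation}
for $f=\beta\alpha^{-1}=\tanh\sum_l\artanh(z_lb)$, whenever $m$ is even and the $z_l$ are small.

For odd $p$ we have $\sum_{\zeta^p=1}\artanh(\zeta x)=\artanh(x^p)$. Let $Q(b)=\sum_pt_pb^p$ be a real odd polynomial. Let $\bz$ consist of $N$ copies of all $p$-th roots of $t_p/N$, for each $p$, where $N$ is even. As $N\to\infty$, $\vt f$ tends to $\vt\tanh Q(b)$ in operator norm. So \eqref{eq:tanh} holds for $f=\tanh Q(b)$. The values $b_j^2$ are bounded and accumulate only at $0$. The non-exceptional $j$ are exactly those with $0<b_j^2<1$, and for them $b_j^2$ determines $\nu_j$. By the Weierstrass theorem, applied to $Q(b)/b$ as a polynomial in $b^2$, we obtain \eqref{eq:tanh} for every small real multiplier $f$. Both sides are polynomials in the values of $f$, and they equal $\det(1-T_if)$. This completes the proof.
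\end{proof}

\section{Selberg zeta functions $Z_\G(s)$}\label{sec:selberg}

In this section $X_1$ and $X_2$ are hyperbolic with Fuchsian ends. Until the final proof, we assume that they satisfy the conclusion of Theorem~\ref{thm:det}. The variable $s$ is real and large.

\subsection{Orthogeodesic expansions}

For $X=\G\backslash\bH^{n+1}$, let $\cB$ be the set of lifts of the components of $\Sigma$. These hyperplanes bound disjoint half-spaces, whose ideal boundaries fill the complement of the limit set. The common perpendicular of two of them, and also its image in $X$, is called an {\it orthogeodesic} (\cite{Ba}). Its endpoints are called {\it feet}, and its length is the {\it height} of either foot. A foot determines its orthogeodesic. Modulo $\G$, there are $O(e^{nd})$ feet of height at most $d$.

Let $\Pi_0\ne\Pi$ be in $\cB$, at distance $d$. For $x\in\Pi_0$, let $|x|$ be the distance from $x$ to the foot of their common perpendicular. The point at distance $r$ from $x$ on the outward normal has distance $\rho$ from $\Pi$, where $\sinh\rho=\cosh r\sinh d\cosh|x|+\sinh r\cosh d$. Thus, as $r\to\infty$,
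\[
 e^{\rho-r}\longrightarrow W_d(x):=\cosh d+\sinh d\cosh|x| .
\]
Its projection to $\Pi$ tends to a point $\sigma_\Pi(x)$. This point lies in the direction parallel to that of $x$, and $\sinh|\sigma_\Pi(x)|=\sinh|x|/W_d(x)$. So $\sigma_\Pi$ is real analytic, maps foot to foot, and its differential there is $e^{-d}$ times parallel transport. Define an operator on $C(\Sigma)$ by
\[
 L_s\phi(x):=\sum_{\Pi\ne\Pi_0}W_{d}(x)^{-s}\phi(\sigma_\Pi(x))\qquad(x\in\Pi_0),
\]
where $d$ and $|x|$ are those belonging to $\Pi$.

Let $r_\Pi$ be the signed distance from $\Pi$, positive outwards, and let $\mathrm{pr}_\Pi$ be the projection to $\Pi$. The Poincar\'e series $\sum_{\Pi\in\cB}Y_j(-r_\Pi)\,\vp_j\circ\mathrm{pr}_\Pi$ is a solution on $X$. Beyond $\Pi_0$, the terms with $\Pi\ne\Pi_0$ add up to $e^{-sr}(\lambda_jL_s\vp_j+o(1))$, where $\lambda_j=\lim_{r\to\infty}e^{sr}Y_j(r)\neq0$. By \eqref{eq:pp}, $T_{kj}=\lambda_k^{-1}\langle L_s\vp_j,\vp_k\rangle\lambda_j$, and hence $\det(1-Tf)=\det(1-L_sf)$.

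Take $f=\sum_{i=1}^kt_if_i$ and extract the coefficient of $t_1\cdots t_k$ in the logarithm. We find that the sum of $\tr(L_sf_1\cdots L_sf_k)$ over the cyclic orderings of $f_1,\dots,f_k$ is the same for $X_1$ and $X_2$. Unfolding gives
\begin{equation}\label{eq:trace}
 \tr(L_sf_1\cdots L_sf_k)=\sum_{a_1,\dots,a_k}\int_{(\bH^n)^k}\prod_{i=1}^kW_{d_i}(x_i)^{-s}f_i(\sigma_{a_i}x_i,x_{i+1})\,dx .
\end{equation}
Here $a_i$ runs over the oriented orthogeodesics of $X$, $d_i$ is its length, $x_i$ runs over the hyperplane on which it starts, $f_i(\cdot,\cdot)$ is the kernel of $f_i$ on $\Sigma$, and indices are taken modulo $k$. Let $J_\ell(s)$ be the part of \eqref{eq:trace} with $d_1+\dots+d_k=\ell$, summed over the cyclic orderings. It is a finite sum of integrals.

\begin{lem}\label{lem:J}
For every $\ell$, the function $J_\ell(s)$ is the same for $X_1$ and $X_2$. This remains true if the $f_i$ are arbitrary functions of the Laplacian which, on both $\Sigma_1$ and $\Sigma_2$, have smooth kernels and vanish at the exceptional eigenvalues.
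\end{lem}
\begin{proof}
The function $\sum_i\log W_{d_i}(x_i)$ is proper and real analytic. Its only critical point is its minimum, with value $\ell$. The kernel of a multiplier is real analytic. Hence the difference of the two functions $J_\ell$ is $\int_\ell^\infty e^{-st}\rho_\ell(t)\,dt$, with $\rho_\ell$ real analytic on $(\ell,\infty)$. The sum over $\ell$ converges absolutely and is zero, so $\sum_{\ell<t}\rho_\ell(t)=0$ for almost all $t$. The values of $\ell$ form a discrete set, and induction gives $\rho_\ell=0$ for each of them. The last assertion follows because the eigenfunction expansion of a smooth kernel converges uniformly.
\end{proof}

\subsection{Counting closed routes}

A {\it polygon} in $X$ is a cyclic sequence $a_1,b_1,\dots,a_k,b_k$, where $a_i$ is an oriented orthogeodesic and the {\it side} $b_i$ is a geodesic path in $\Sigma$, possibly constant, from the end of $a_i$ to the start of $a_{i+1}$. We take $k\ge3$. The initial and final unit tangents of a non-constant side are denoted by $\tau_i^-$ and $\tau_i^+$. Tangent spaces of $\Sigma$ at the two ends of an orthogeodesic are identified by parallel transport.

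If $b_i$ is constant, then $a_{i+1}$ is the reverse of $a_i$, and we call $a_i,b_i,a_{i+1}$ a {\it stop} at the initial foot of $a_i$. An orthogeodesic between two non-constant sides is called a {\it crossing}. A {\it route} is a polygon with a distinguished first side such that
\begin{itemize}
\item there are at least three non-constant sides, and no two constant sides are adjacent;
\item there is at most one crossing, and the two sides meeting it are not perpendicular to each other.
\end{itemize}
Thus a route is a closed broken geodesic on $\Sigma$ with vertices at feet, which may jump once along an orthogeodesic. Its {\it data} are the ordered list of the lengths of its sides, together with the height and the angle at each stop and at the crossing.

\begin{prop}\label{prop:routes}
The numbers of routes with given data in $X_1$ and in $X_2$ are equal.
\end{prop}
\begin{proof}
We apply Laplace's method to $J_\ell(s)$. Since
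\[
 \log W_d(x)=d+\frac{|x|^2}{2(1+\coth d)}+O(|x|^4),
\]
we attach to a polygon independent centered Gaussian vectors $\xi_i$, tangent to $\Sigma$ at the start of $a_i$, with covariance $(1+\coth d_i)I$. Put
\[
 \eta_i:=\begin{cases}\langle\xi_{i+1},\tau_i^+\rangle-e^{-d_i}\langle\xi_i,\tau_i^-\rangle\in\bR&(b_i\text{ non-constant}),\\
 \xi_{i+1}-e^{-d_i}\xi_i\in\bR^n&(b_i\text{ constant}).\end{cases}
\]
When $x_i=\exp(\xi_i/\sqrt s)$, the geodesic near $b_i$ from $\sigma_{a_i}x_i$ to $x_{i+1}$ has length $|b_i|+\eta_i/\sqrt s+O(1/s)$ in the first case and $|\eta_i|/\sqrt s+O(1/s)$ in the second.

Fix $r_1,\dots,r_k\ge0$. Let $\psi_i\in C_c^\infty(\bR)$ if $r_i>0$, and let $\psi_i\in C_c^\infty(\bR^n)$ be radial if $r_i=0$. The point-pair invariant $\psi_i(\sqrt s(\dist(x,y)-r_i))$ on $\bH^n$ defines the same function of the Laplacian on $\Sigma_1$ and on $\Sigma_2$. Let $f_i$ be its product with $s^{-N}P(\Delta)$, where $P$ is a monic polynomial of degree $N$ vanishing at all exceptional eigenvalues. In the rescaled variable, the point-pair invariant of $f_i$ has bounded support and converges uniformly to $\Delta_{\rm eucl}^N\psi_i$. By dominated convergence, $e^{s\ell}(s/2\pi)^{kn/2}J_\ell(s)$ tends to
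\begin{equation}\label{eq:limit}
 \sum_{\mathcal P}\varpi(\mathcal P)\,\bE\prod_{i=1}^k(\Delta_{\rm eucl}^N\psi_i)(\eta_{(i)}),\qquad\varpi(\mathcal P):=\prod_i(1+\coth d_i)^{n/2}.
\end{equation}
Here $\mathcal P$ runs over the polygons with $\sum d_i=\ell$ whose sides are numbered $1,\dots,k$, in any order, so that side number $i$ has length $r_i$. The variable $\eta_{(i)}$ is the one belonging to that side. By Lemma~\ref{lem:J}, \eqref{eq:limit} is the same for $X_1$ and $X_2$.

Average the measure $\sum_{\mathcal P}\varpi(\mathcal P)\,\mathrm{law}(\eta_{(1)},\dots,\eta_{(k)})$ over $O(n)$ in each vector variable. We have shown that its Fourier transforms for $X_1$ and $X_2$ agree wherever none of the $k$ dual variables is zero. By continuity they agree everywhere. Now, for real $\beta_i$ and $t_i\ge0$, Gaussian integration gives
\[
 \bE\exp\Bigl(\sum_{r_i>0}\beta_i\eta_{(i)}-\sum_{r_i=0}t_i|\eta_{(i)}|^2\Bigr)=C_{\mathcal P}(t)\,e^{Q_{\mathcal P}(\beta,t)},
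\]
where $C_{\mathcal P}(0)=1$ and $Q_{\mathcal P}$ is a quadratic form in $\beta$ depending analytically on $t$. Exponentials of distinct quadratic forms are linearly independent. Using this for generic $t$ and letting $t\to0$, we conclude that
\begin{equation}\label{eq:count}
 \sum_{\mathcal P:\ Q_{\mathcal P}=Q}\varpi(\mathcal P)\quad\text{is the same for $X_1$ and $X_2$, for every function $Q$.}
\end{equation}

It remains to see what $Q_{\mathcal P}$ remembers. Put $Z=\sum\beta_i\eta_{(i)}$. At $t=0$ we have $Q_{\mathcal P}=\frac12\Var Z$ and $\p_{t_i}Q_{\mathcal P}=-|\Cov(\eta_{(i)},Z)|^2$. With the sides indexed in cyclic order, non-adjacent sides are independent, and
\begin{align*}
 \Var\eta_i&=\coth d_i+\coth d_{i+1}&&(b_i\text{ non-constant}),\\
 \Cov(\eta_{i-1},\eta_i)&=-\langle\tau_{i-1}^+,\tau_i^-\rangle/\sinh d_i&&(b_{i-1},b_i\text{ non-constant}),\\
 |\Cov(\eta_i,Z)|^2&=|\beta_{i-1}\tau_{i-1}^++\beta_{i+1}\tau_{i+1}^-|^2/\sinh^2d_i&&(b_i\text{ constant}).
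\end{align*}
In the last line, a term is omitted if the corresponding side is constant.

Let $r_i$, $\ell$ and $Q$ be those of a route, numbered in its natural order. Different vertices involve independent vectors $\xi_i$, so $Q$ depends only on the data. Conversely, let $Q_{\mathcal P}=Q$. The third formula identifies the two neighbours of each constant side of $\mathcal P$, and also the height and the angle there. If the route has a crossing, the second formula shows that the two corresponding sides of $\mathcal P$ are adjacent. The first formula then gives the height of the crossing, because the other end of either side is a stop, and the second gives its angle. Hence either $\mathcal P$ or its reverse is a route with the given data. So the sum in \eqref{eq:count} is $2\varpi$ times the number of these routes, where $\varpi>0$ depends only on the data.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sunada}}

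We regard each hyperplane as a hyperboloid in a Lorentz space $\bR^{n,1}$, so that $\langle x,y\rangle=-\cosh\dist(x,y)$. A subset of a hyperplane is called Zariski dense if no non-zero polynomial function on the hyperplane vanishes on it.

Fix $\Pi\in\cB_1$. There is a ball $O\subset\Pi$ in which the feet are Zariski dense. Indeed, the feet on $\Pi$ accumulate at the projection of every limit point outside $\p\Pi$, and the projection is a rational map. So it suffices to recall that every non-empty relatively open subset $U$ of the limit set is Zariski dense in $S^n$. To see this, shrink $U$ until its Zariski closure $V$ is minimal and $\gamma U\subset U$ for some $\gamma\in\G_1$ with attracting fixed point in $U$. Then $\gamma V=V$, so $V$ contains the whole limit set. The latter is Zariski dense because $\G_1$ is, the convex core having non-empty interior.

\begin{lem}\label{lem:rigid}
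There are a finite set $S$ of feet on $\Pi$, spanning $\bR^{n,1}$, and a non-zero polynomial function $P$ on $\Pi$, vanishing on $S$, with the following property. Let $x\in O$ with $P(x)\ne0$, let $l\in\{1,2\}$, and let $x'\in\Pi'\in\cB_l$. Suppose that $q\mapsto q'$ is a height-preserving map from $S$ to the feet on $\Pi'$ such that $\dist(x',q')=\dist(x,q)$ for all $q\in S$. Then there is an isometry $g$ of $\bH^{n+1}$ with $g\cB_1=\cB_l$, $gx=x'$ and $gq=q'$ for all $q\in S$.
\end{lem}
\begin{proof}
Choose a basis $S_0$ of $\bR^{n,1}$ consisting of feet. Consider the isometries which map $\Pi$ to a member of $\cB_l$, respecting the outward sides, and which map $S_0$ to feet of the same heights. They form finitely many cosets $\G_lg$. If such a $g$ maps every foot on $\Pi$ to a foot of the same height, then $g\cB_1\subset\cB_l$. In that case $g\cB_1=\cB_l$, since the ideal boundaries of the half-spaces of $g\cB_1$ are already dense in $S^n$. For each of the other cosets, add to $S_0$ a foot at which the condition fails. Let $S$ be the resulting set.

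As $O$ is bounded, only finitely many maps $q\mapsto q'$ can occur, modulo $\G_l$. Fix one, and let $V$ be the set of $x\in\Pi$ for which there is $x'\in\Pi'$ with $\langle x',q'\rangle=\langle x,q\rangle$ for all $q\in S$. If $V$ is not Zariski dense, we include in $P$ a factor vanishing on it. Suppose that $V$ is Zariski dense. Then every linear relation among the $q'$ holds among the $q$. Since $S$ spans, $q'=\mathsf Aq$ for a linear isomorphism $\mathsf A$, and $x'=(\mathsf A^*)^{-1}x$. The identity $\langle x',x'\rangle=\langle x,x\rangle$ on $V$ shows that $\mathsf A$ is orthogonal, and so $x'=\mathsf Ax$. Extend $\mathsf A$ to an isometry $g$ respecting the outward sides. By the choice of $S$, we have $g\cB_1=\cB_l$. Finally, include in $P$ a factor vanishing on $S$.
\end{proof}

For a foot $x\in O$ with $P(x)\ne0$, let the {\it star} at $x$ be the path
\[
 x\to q_1\to x\to q_2\to\cdots\to q_N\to x\qquad(S=\{q_1,\dots,q_N\}),
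\]
with a stop at every vertex. A lifted path with the same data turns straight back at each $q_i'$, and so returns each time to its starting point $x'$. By Lemma~\ref{lem:rigid}, it is the image of the star under an isometry $g$ with $g\cB_1=\cB_l$. This $g$ is unique, since $S$ spans.

We are now ready to prove the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:sunada}]
That (iv) implies (i) and (ii) is Sunada's theorem, in the form given by transplantation (\cite{Su,Be,BGP}). Clearly (ii) implies (iii). Assume (i) or (iii). Then Theorem~\ref{thm:det} applies, and with it Proposition~\ref{prop:routes}.

A star is a route in $X_1$, so there is a route with the same data in $X_2$. Hence $g\cB_1=\cB_2$ for some $g$, and after conjugation $\cB_1=\cB_2=:\cB$. Let $\Lambda$ be the stabilizer of $\cB$, which is that of the limit set. By the finiteness noted at the beginning of the proof of Lemma~\ref{lem:rigid}, $\G_1$ and $\G_2$ have finite index in $\Lambda$. In particular, $\Lambda$ is discrete. Let $\pi_l$ be its permutation character on $\G_l\backslash\Lambda$.

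Let $1\ne\gamma\in\Lambda$. An isometry preserving every member of $\cB$ fixes the limit set pointwise and is trivial. So we can choose $\Pi\in\cB$ with $\gamma\Pi\ne\Pi$. Let $p\in\Pi$ and $\bar p\in\gamma\Pi$ be the feet of their common perpendicular. Take $O,S,P$ for $\Pi$, and use their images under $\gamma$ for $\gamma\Pi$. For feet $x\in O$ and $y\in\gamma O$, consider the path
\[
 (\text{star at }x)\ \to\ p\ \Rightarrow\ \bar p\ \to\ (\text{star at }y)\ \to\ \gamma x,
\]
where $\Rightarrow$ is a crossing. Extend it to a $\gamma$-periodic path $\mathcal W$. Let $\angle(x,y)$ be the angle at the crossing. We choose $x,y$ so that $P(x)P(\gamma^{-1}y)\ne0$, $x\ne p$, $y\notin\{\bar p,\gamma x\}$, $\angle(x,y)\ne\frac\pi2$, and the following hold.
\begin{itemize}
\item[(a)] No other foot on $\Pi$ has the same height and the same distance from $x$ as $p$.
\item[(b)] If $1\ne h\in\Lambda$ preserves $\gamma\Pi$, then $\dist(\bar p,hy)\ne\dist(\bar p,y)$ or $\angle(x,hy)\ne\angle(x,y)$.
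\item[(c)] If $1\ne h\in\Lambda$ preserves $\gamma\Pi$, then $\dist(y,h\gamma x)\ne\dist(y,\gamma x)$.
\end{itemize}
Such a choice is possible by Zariski density. Indeed, since $x$ and $y$ range over bounded sets, only finitely many feet and elements $h$ are relevant. Each of them excludes only the solutions of a non-trivial linear or bilinear equation, because $h$ acts non-trivially on $\gamma\Pi$. In (b) we use the distance if $h\bar p\ne\bar p$, and the angle if $h\bar p=\bar p$.

If $g\in\Lambda$ and $g\gamma g^{-1}\in\G_l$, then one period of $g\mathcal W$ projects to a route in $X_l$. Its data do not depend on $g$ or $l$, and distinct cosets $\G_lg$ give distinct routes.

Conversely, lift a route in $X_l$ with these data to a periodic path. Its first star is the image of the star at $x$ under some $g\in\Lambda$. By (a), the next vertex is $gp$, and the path crosses to $g\bar p$. The following star is the image of the star at $y$ under some $gh$, where $h\in\Lambda$ preserves $\gamma\Pi$, and $h=1$ by (b). In the same way, (c) shows that the first star of the next period is the image under $g$ of the star at $\gamma x$. The deck transformation which shifts the lift by one period is therefore $g\gamma g^{-1}$.

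Consequently, the number of routes in $X_l$ with these data is
\[
 \#\{\G_lg\in\G_l\backslash\Lambda\mid g\gamma g^{-1}\in\G_l\}=\pi_l(\gamma).
\]
Proposition~\ref{prop:routes} gives $\pi_1(\gamma)=\pi_2(\gamma)$ for all $\gamma\ne1$. Taking $\gamma$ in the kernel of both permutation representations, we also get $\pi_1(1)=\pi_2(1)$. This proves (iv).
\end{proof}

\section{Manifolds with generic ends}\label{sec:generic}

In this last section we prove Theorem~\ref{thm:generic}. A generic metric contains a sequence of very weak pairs of point-like scatterers accumulating on $\{r=R\}$. A mode with large $\nu_j$ decays rapidly inwards, and so detects only one such pair. The trace of $T(\ka)$ on its eigenspace then measures the Green function between the two points.

\subsection{Construction of the set $\cM^*$}

Fix a component $\Sigma_0$ of $\Sigma$, and identify it with $\{R\}\times\Sigma_0$. Let $d(x,y)$ be the distance for the metric $h$. Let $\rho_0>0$ be sufficiently small if $n\ge2$, and half the length of $\Sigma_0$ if $n=1$. We use the following standard consequence of the wave parametrix (\cite[\S5.1]{So}; for $n=1$ it is Poisson summation). If $\Psi$ is a Schwartz function with $\hat\Psi\in C_c^\infty((0,\rho_0))$, then, as $\Omega\to\infty$,
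\begin{equation}\label{eq:sogge}
 \sum_j\Psi(\Omega-\nu_j)\vp_j(x)\vp_j(y)=\Omega^{\frac{n-1}2}e^{i\Omega d(x,y)}\bigl(A_0(x,y)+O(\Omega^{-1})\bigr)
\end{equation}
for $0<d(x,y)<\rho_0$. The $O$-term is locally uniform together with its derivatives, and $A_0(x,y)\ne0$ if $\hat\Psi(d(x,y))\neq0$. Near the diagonal, the left-hand side is $O(\Omega^{-\infty})$ with all derivatives.

A {\it probe} is a quadruple $\mathfrak p=(x,y,k,k')$, where $x,y\in\Sigma_0$ with $0<d(x,y)<\rho_0$, and $k,k'$ are symmetric $2$-tensors of $\bR\times\Sigma$ at $x,y$. If $n=1$, we require $k$ and $k'$ to be equal to $g_0$. Fix a countable dense set of probes, and a large integer $N$ depending only on $n$. For large $\Omega\in\bN$, put
\[
 \delta:=\Omega^{-N},\qquad\e:=e^{-\sqrt\Omega}.
\]
Let $b_{\mathfrak p,\Omega}$ be the tensor field obtained by mollifying $k\delta_x+k'\delta_y$ at scale $\delta$ in fixed charts, and translating the result by $-2\delta$ in $r$. Here the Dirac masses are taken with respect to the volume of $g_0$. The support lies in $r<R$, and $\e b_{\mathfrak p,\Omega}\to0$ in $C^\infty$ as $\Omega\to\infty$. Consider the condition
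\begin{equation}\label{eq:good}
 \sup_{r\ge R-\Omega^{-1/4}}|g-g_0-\e b_{\mathfrak p,\Omega}|<\e^2 .
\end{equation}
Let $\cM^*$ be the set of $g\in\cM$ which, for each of our probes, satisfy \eqref{eq:good} for infinitely many $\Omega$.

\begin{lem}
$\cM^*$ is a dense $G_\delta$ subset of $\cM$.
\end{lem}
\begin{proof}
For given $\mathfrak p$ and $l$, the set of $g$ satisfying \eqref{eq:good} for some $\Omega\ge l$ is open. Every $g\in\cM$ agrees with $g_0$ to infinite order at $r=R$, and is therefore a limit of metrics $g'$ equal to $g_0$ near $r=R$. For large $\Omega$, the metric $g'+\e b_{\mathfrak p,\Omega}$ satisfies \eqref{eq:good} and is close to $g'$. So this open set is dense, and Baire's theorem applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generic}}

Let $X_1,X_2$ have the end $g\in\cM^*$ and the same resonances in a left half-plane. Fix a real $\ka>A$, so that $\mu>0$. On the common end, the kernel $H$ of $G_1(\ka)-G_2(\ka)$ is annihilated by $\Delta_g+\mu$ in each variable. In particular, it is smooth.

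\begin{prop}\label{prop:H}
Let $x,y\in\Sigma_0$ with $d(x,y)\le\rho_0$. If $n=1$, then $H(x,y)=0$. If $n\ge2$, then every mixed second derivative $\p_{x^a}\p_{y^b}H(x,y)$ vanishes, including those in the direction $\p_r$.
\end{prop}
\begin{proof}
The function $Y_j(-r)$ is positive and increasing on $\bR$. By the WKB method, its logarithmic derivative therefore has a complete asymptotic expansion
\begin{equation}\label{eq:wkb}
 N_j(r)\sim\nu_j\sech r+\sum_{i\ge0}N^{(i)}(r)\nu_j^{-i}\qquad(j\to\infty),
\end{equation}
uniformly on $[R-1,R]$. Let $\chi(r)$ be equal to $0$ for $r\le R-\frac34$ and to $1$ for $r\ge R-\frac12$. Put
\[
 v_j:=\chi(r)\frac{Y_j(-r)}{Y_j(-R)}\vp_j,\qquad\psi_j:=(\Delta_g+\mu)v_j,\qquad I_j(u):=\int u\psi_j\,d\mathrm{vol}_g .
\]
The function $\psi_j$ has compact support. On $X_i$ we have $u_j/Y_j(-R)=v_j-G_i\psi_j$, since the difference is a solution in $L^2$. Green's formula for $H\psi_j$ and $v_j$ gives
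\[
 (I_j\otimes I_j)(H)=\frac{2M_j}{Y_j(-R)^2}\,(T_1-T_2)_{jj}.
\]
By Theorem~\ref{thm:det}, the sum of these numbers over any non-exceptional eigenspace is zero. Hence, for $\Psi$ as above and large $\Omega$,
\begin{equation}\label{eq:zero}
 \sum_{\Omega/2\le\nu_j\le2\Omega}\Psi(\Omega-\nu_j)\,(I_j\otimes I_j)(H)=0 .
\end{equation}

Take one of our probes $(x,y,k,k')$, and let $\Omega\to\infty$ through values satisfying \eqref{eq:good}. For $\Omega/2\le\nu_j\le2\Omega$, \eqref{eq:wkb} shows that $v_j$ and $dv_j$ are $O(\exp(-\Omega^{3/4}/C))$ on $r\le R-\Omega^{-1/4}$. The same bound holds everywhere for $(\Delta_{g_0}+\mu)v_j$. This is smaller than any power of $\e$. Up to such an error, $I_j(u)$ is the difference between the integrals $\int(\langle du,dv_j\rangle+\mu uv_j)\,d\mathrm{vol}$ over $R-\Omega^{-1/4}\le r\le R$ for the metrics $g$ and $g_0$. We linearize this difference by means of \eqref{eq:good}. The quadratic terms are $O(\e^2\Omega^{O(1)})$, and we obtain
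\[
 \e^{-1}I_j(u)=\mathcal L_k(u,v_j)(x)+\mathcal L_{k'}(u,v_j)(y)+O\bigl(\Omega^{C_n-N}\|u\|_{C^2}\bigr).
\]
Here $C_n$ depends only on $n$, and
\[
 \mathcal L_k(u,v):=a_k(du,dv)+\tfrac\mu2(\tr k)uv,\qquad a_k:=\tfrac12(\tr k)g_0-k,
\]
with indices raised by $g_0$. If $N$ is large enough, the total contribution of the error terms to $\e^{-2}$ times \eqref{eq:zero} is $O(\Omega^{-1})$. In the main terms, the sum may be extended to all $j$ at a cost of $O(\Omega^{-\infty})$.

On $r=R$ we have $v_j=\vp_j$ and $\p_rv_j=N_j(R)\vp_j$. By \eqref{eq:wkb}, the product $N_j(R)^p\Psi(\Omega-\nu_j)$ has an asymptotic expansion $\sum_{i\ge0}\Omega^{p-i}\Psi_i(\Omega-\nu_j)$, in which $\Psi_0=(\sech R)^p\Psi$ and every $\Psi_i$ is a polynomial multiple of $\Psi$. So \eqref{eq:sogge} applies to each term. The terms involving $x$ twice, or $y$ twice, are $O(\Omega^{-\infty})$. Choose $\Psi$ with $\hat\Psi(d(x,y))\ne0$, and consider the remaining terms.

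If $n=1$, then $a_k=a_{k'}=0$, and they add up to $2\mu^2H(x,y)e^{i\Omega d}A_0+O(\Omega^{-1})$. Hence $H(x,y)=0$.

If $n\ge2$, they add up to
\[
 2\Omega^{\frac{n+3}2}e^{i\Omega d}\Bigl(A_0\sum_{a,b}(a_k\xi)^a(a_{k'}\xi')^b\,\p_{x^a}\p_{y^b}H(x,y)+O(\Omega^{-1})\Bigr),
\]
where $\xi=\sech R\,dr+i\,d_xd(x,y)$ and $\xi'=\sech R\,dr+i\,d_yd(x,y)$. So the sum over $a,b$ vanishes.

By continuity, these conclusions hold for all probes. For $n\ge2$ the map $k\mapsto a_k$ is bijective, since $\tr a_k=\frac{n-1}2\tr k$. We may thus take $a_k=V\otimes V$ and $a_{k'}=V'\otimes V'$ for arbitrary vectors $V,V'$. As $\xi(V)\xi'(V')\ne0$ for generic $V,V'$, the mixed Hessian vanishes. The cases $d(x,y)=0$ and $d(x,y)=\rho_0$ follow by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Put $U=[R,\infty)\times\Sigma_0$. We claim that $H=0$ on $U\times U$. The function $H$, and each of its derivatives in one variable, is a square integrable solution on $U$ in the other variable.

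If $n=1$, then $H$ vanishes on $\Sigma_0\times\Sigma_0$ by Proposition~\ref{prop:H}. Since $\mu>0$, uniqueness for the Dirichlet problem on $U$, applied in each variable, gives the claim.

Let $n\ge2$, and let $O\subset\Sigma_0$ be a small ball. A square integrable solution $u$ on $U$ whose full differential vanishes on $O$ is zero. Indeed, by unique continuation, $u$ is a multiple of the radial solution $\phi$ with $\phi(R)=1$ and $\phi'(R)=0$. This solution satisfies $\phi\ge1$ because $\mu>0$, and so is not square integrable. By Proposition~\ref{prop:H}, we may apply this first to $\p_{y^b}H(\cdot,y)$ for $y\in O$, and then to $H(x,\cdot)$ for $x\in U$. This proves the claim.

Thus the resolvents of $X_1$ and $X_2$ have the same kernel on $U\times U$ for all large $\mu$. By the uniqueness of the Stieltjes transform, the same holds for their spectral measures, and hence for their wave propagators. Finally, a complete connected Riemannian manifold of dimension at least two is determined up to isometry by the operator which takes a source supported in a fixed non-empty open set to the restriction to that set of the resulting solution of the wave equation (\cite[Theorem 2]{HLOS}). Therefore $X_1$ and $X_2$ are isometric.
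\end{proof}

\end{document}
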